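# Classical Euler flows that dissipate energy at the wall

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider finite energy solutions of the incompressible Euler equations in a bounded domain with impermeable boundary, and we show that the wall alone can create or destroy kinetic energy. For a dense set of initial data in the unit disc, every energy profile with small enough derivative is realized by a solution which is *classical* in the open disc. In particular, such solutions are not unique, even among those with strictly decreasing energy. The proof does not use convex integration. It is based on infinitely many rows of concentrated vortices accumulating at the boundary, each of which steers the previous one. In the opposite direction, we prove that on every bounded Lipschitz domain the energy is conserved if $u\in L^3_tW^{1/3,3}_x$, with no assumption on the pressure.

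## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded Lipschitz domain. We study the Euler equations
$$
\partial_tu+\operatorname{div}(u\otimes u)+\nabla p=0,\quad \operatorname{div}u=0\quad\text{in }\Omega\times(0,T),\qquad u\cdot n=0\quad\text{on }\partial\Omega\times(0,T).\tag{1.1}
$$
The last two conditions mean that $u(t)$ belongs to $L^2_\sigma(\Omega)$, the closure in $L^2$ of the smooth, compactly supported, divergence-free fields. A *weak solution* is a field $u\in L^2(0,T;L^2_\sigma)$ which satisfies the first equation against divergence-free test fields compactly supported in $\Omega\times(0,T)$.

### 1.1. The energy flux at the wall

If $(u,p)$ is a classical solution inside $\Omega$, then for every $\chi\in C_c^\infty(\Omega)$
$$
\frac d{dt}\int_\Omega\chi\,\frac{|u|^2}2=\int_\Omega\Big(\frac{|u|^2}2+p\Big)u\cdot\nabla\chi .
$$
The total energy can therefore change only if the right-hand side survives as $\chi\uparrow1$, that is, if energy crosses a wall which no mass crosses. We ask whether this can happen, and which regularity of the velocity prevents it.

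### 1.2. Previous results

Without boundaries, the energy is conserved above the Onsager exponent $1/3$ [CET, CCFS] and may fail to be conserved below it [I]. Bardos and Titi [BT] proved conservation on $C^2$ domains for $u\in L^3_tC^\alpha(\overline\Omega)$, $\alpha>1/3$. Later criteria [BTW, DN, NN, DI] ask for Onsager regularity only in the interior, and add hypotheses on both velocity and pressure near the wall. For a flat wall, [RRS] avoids the pressure but assumes continuity at the boundary.

These results motivated the study of the pressure up to the boundary, see [BBT] and the references therein. In particular, De Rosa, Latocca and Stefani [DLS] showed that it is twice as regular as a Hölder continuous velocity.

Drivas and Nguyen [DN] raise the possibility that the boundary layer itself contributes to anomalous dissipation. In two dimensions the question is natural, since interior bounds on the velocity can rule out anomalous dissipation away from the wall [BLL]. However, the known non-conservative solutions, including those of [BSW] in an annulus, are rough inside the fluid. We are not aware of an example showing that any hypothesis at the wall is needed once the solution is regular in the interior.

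### 1.3. New main results

Let $\mathbb D$ be the open unit disc.

**Theorem 1.1.** *Let $T>0$. There is a dense subset of $L^2_\sigma(\mathbb D)$ whose elements $u^0$ are smooth in $\mathbb D$ and have the following property. There is $c_0>0$ such that, for every $e\in C^1([0,T])$ with $e(0)=\frac12\|u^0\|_{L^2}^2$ and $|e'|\le c_0$, there exist*
$$
u\in C([0,T];L^2_\sigma(\mathbb D))\cap C^1([0,T];C^\infty(\mathbb D)),\qquad p\in C([0,T];C^\infty(\mathbb D))
$$
*which solve the Euler equations pointwise in $\mathbb D\times[0,T]$, with $u(0)=u^0$ and*
$$
\frac12\int_{\mathbb D}|u(t)|^2=e(t)\qquad\text{for all }t\in[0,T].
$$

Thus no amount of interior smoothness in space implies energy conservation. Nor does it imply uniqueness: each of these data has a continuum of classical solutions with strictly decreasing energy. The same holds in the periodic pipe $\mathbb D\times\mathbb T$, by taking solutions independent of the third variable.

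The second result excludes the phenomenon under a critical assumption on the velocity alone.

**Theorem 1.2.** *Let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain and let $u\in L^3(0,T;W^{1/3,3}(\Omega))$ be a weak solution of (1.1). Then $\|u(t)\|_{L^2}$ is constant for a.e. $t$.*

This contains the theorem of [BT] and covers $L^3_tB^\alpha_{3,\infty}(\Omega)$ for every $\alpha>1/3$. Note that functions in $W^{1/3,3}$ need not have a trace.

We describe the idea behind Theorem 1.1. A vortex of circulation $\Gamma$ at distance $h$ from the wall travels along it with speed $\Gamma/4\pi h$, and its energy grows with $h$. From far away, a row of such vortices looks like a layer of dipoles. Modulating the row therefore produces a potential flow, which can raise or lower slower vortices lying farther from the wall.

We let the first row store the desired energy, the second row steer the first, the third steer the second, and so on. With $K$ rows, only the last one needs an external control, and this control disappears into the wall as $K\to\infty$. Each row also cancels the errors left by the previous one in the energy and in the low Fourier modes. This gives the exact profile $e$ and the differentiability in time.

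Steering point vortices by other vortices or from the boundary is studied in [DG, AHY], and the recursion resembles backstepping in control theory. Concentrated vortices have recently been used to prove non-uniqueness for planar flows with unbounded vorticity [C, HQSZ]. Our confinement estimate follows the strategy of Meyer [Me], which builds on [MP, ISG]. We need a version for external fields that are only Hölder continuous in time.

### 1.4. Organization of the paper

Section 2 collects the tools and Section 3 treats a single vortex. In Section 4 we define the rows and reduce Theorem 1.1 to uniform estimates for finitely many of them. These are proved in Section 5. Theorem 1.2 is proved in Section 6, and Section 7 contains final comments.

## 2. Preliminaries

### 2.1. Coordinates near the circle

We identify $\mathbb R^2$ with $\mathbb C$ and set $\nabla^\perp=(\partial_2,-\partial_1)$ and $\mathcal N(z)=-\frac1{2\pi}\log|z|$. A vorticity $\omega$ in $\mathbb D$ has stream function $\psi=G\omega$ and velocity $\nabla^\perp\psi\in L^2_\sigma$, where
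$$
G(z,z')=\mathcal N(z-z')+\tfrac1{2\pi}\log|1-z\bar z'| .
$$
In the coordinates $z=e^{ix-y}$, particles move by $(\dot x,\dot y)=e^{2y}(\partial_y\psi,-\partial_x\psi)$, and
$$
G=\frac1{4\pi}\log\frac{\cosh(y+y')-\cos(x-x')}{\cosh(y-y')-\cos(x-x')} .
$$
Let $P(x,y)=\frac1{2\pi}\frac{\sinh y}{\cosh y-\cos x}$ be the Poisson kernel. For $y,y'\le1$ and $r=|z-z'|$, direct computation gives
$$
0\le G\lesssim\frac{yy'}{r^2},\qquad|\partial_xG|\lesssim\frac{yy'}{r^3},\qquad|\partial_x^mP(x,y)|\lesssim\frac y{(|x|+y)^{2+m}}\quad(|x|\le\pi),\tag{2.1}
$$
$$
\partial_xG=y'\,\partial_xP(x-x',y)\,\big(1+O(y'/y)\big)\qquad\text{if }y'\le y/2.\tag{2.2}
$$

### 2.2. Two classical facts

Since $\nabla\mathcal N$ is odd, for $f\ge0$ and any vector field $b$ we have
$$
\Big|\int f\,b\cdot\nabla(\mathcal N*f)\Big|\lesssim\iint\frac{|b(z)-b(z')|}{|z-z'|}f(z)f(z'),\tag{2.3}
$$
and likewise with $\nabla^\perp$ in place of $\nabla$.

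Next, let $W$ be a divergence-free drift, compactly supported in $\mathbb D$, whose spatial derivatives are all bounded on $[0,T]$. For data in $C_c^\infty(\mathbb D)$, the equation
$$
\partial_t\omega+(\nabla^\perp G\omega+W)\cdot\nabla\omega=0\tag{2.4}
$$
has a unique solution on $[0,T]$ which is smooth in space. Its $C^m$ norms are bounded in terms of the datum, $T$ and the bounds on $W$. For $W=0$ this is [K], and the proof by the log-Lipschitz estimate is unaffected by the drift.

### 2.3. Fourier cutoffs

Fix an even function $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Let $\Pi_k$ be the multiplier $\chi(2^{-k}n)$ on $\mathbb R/2\pi\mathbb Z$, and let $\kappa_k$ be its kernel. If points $p_a$ on the circle have gaps between $L/2$ and $2L$, with $L\le2^{-k}$, then
$$
L\sum_a\sup_{|s|\le2^{-k}}|\kappa_k^{(m)}(x-p_a+s)|\lesssim2^{mk}.\tag{2.5}
$$

## 3. Interior of a vortex

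Fix a radial, non-increasing function $0\le\eta\in C_c^\infty(B_1)$ with integral one. Set $\vartheta=9/25$ and $H(f)=\frac12\int f\,(\mathcal N*f)$.

**Proposition 3.1.** *Let $R$ be small enough, $\sigma=R^4$, $\Lambda=R^{-1/200}$ and $T_1\le1$. Let $\phi$, defined on $\overline B_R\times[0,T_1]$, satisfy $\phi(0,t)=0$, $\nabla\phi(0,t)=0$ and*
$$
|\nabla^2\phi|\le\Lambda,\qquad|\nabla^2\phi(z,t)-\nabla^2\phi(z,t')|\le\Lambda|t-t'|^\vartheta .
$$
*Let $f$ be smooth in space, supported in $\overline B_R$, and solve*
$$
\partial_tf+\big(\nabla^\perp(\mathcal N*f+\phi)+b\big)\cdot\nabla f=0,\qquad b(t)=-\int f\,\nabla^\perp\phi,\qquad f(0)=\sigma^{-2}\eta(\cdot/\sigma).
$$
*Then $f$ is supported in $B_{R/2}$ and $0\le H(f(0))-H(f(t))\le R^2$.*

*Proof.* The function $f(t)$ is a rearrangement of $f(0)$ with barycenter $0$. By Riesz's inequality, $\delta(t):=H(f(0))-H(f(t))\ge0$. Set $J=\sigma+\sup_t\int|z|f$.

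*Step 1: splitting the field.* Extend $\phi$ constantly in time. Let $\phi_1(z,\cdot)$ be the mollification of $\phi(z,\cdot)$ in time at the scale $s(z)=\sigma^2+|z|^2$, and let $\phi_2=\phi-\phi_1$. The $C^\vartheta$ seminorm in time of $\nabla^m\phi(z,\cdot)$ is $O(\Lambda|z|^{2-m})$. Each derivative with respect to time or to the scale costs $s^{-1}$, and $|\nabla s|\lesssim s^{1/2}$. Hence, for $m\le2$,
$$
|\nabla^m\phi_1|\lesssim\Lambda s^{1-m/2},\qquad|\partial_t\phi_1|\lesssim\Lambda s^\vartheta,\qquad|\nabla^m\phi_2|\lesssim\Lambda s^{\vartheta+1-m/2}.
$$

*Step 2: the energy deficit.* We have
$$
\frac d{dt}\Big(H(f)+\int f\phi_1\Big)=\int f\,\partial_t\phi_1+\int f\,(\nabla^\perp\phi_2+b)\cdot\nabla(\mathcal N*f+\phi_1).
$$
For the term with $\mathcal N*f$ we use (2.3), noting that the difference quotients of $\nabla\phi_2$ are $O(\Lambda(s(z)^\vartheta+s(z')^\vartheta))$. Since $|b|\le\Lambda\int|z|f$, the right-hand side is $O(\Lambda^2\int s^\vartheta f)$, and so is $\int f\phi_1$. By Jensen's inequality,
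$$
\delta\lesssim\Lambda^2J^{2\vartheta}.\tag{3.1}
$$

*Step 3: the first moment.* Write $f=f_1+f_2$, where $f_1=f1_A$ has mass $m$. The symmetric decreasing rearrangements of $f_1$ and $f_2$ are supported in $\overline B_\sigma$. If we center them at distance $2\sigma$, their sum is a rearrangement of $f$. Riesz's inequality, applied to $f_1$, to $f_2$ and to this sum, together with Newton's theorem, gives
$$
2\pi\delta\ge\iint\log\frac{|z-z'|}{2\sigma}\,f_1(z)f_2(z').
$$
As $f\lesssim\sigma^{-2}$, the negative part of the logarithm contributes at least $-Cm$.

Let the coordinates of $z_*$ be medians of the two marginals of $f$. Let $A$ be one of the four coordinate half-planes at distance $M\sigma$ from $z_*$. Half of the total mass lies at distance at least $M\sigma$ from $A$, so $2\pi\delta\ge m(\frac12\log\frac M2-C)$. For a large absolute constant $M$ we obtain $m\le\delta$.

Thus $\int|z-z_*|f\lesssim\sigma+R\delta$, and the same bound holds for $|z_*|$ because the barycenter is $0$. With (3.1), this gives $J\lesssim R^4+R\Lambda^2J^{18/25}$. For small $R$ we conclude that
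$$
J\le R^{7/2},\qquad\delta\le R^{5/2}.
$$

*Step 4: the support.* Let $m(r)=\sup_t\int_{|z|>r}f$, so that $m(R/4)\lesssim R^{5/2}$. Put $\varrho=\mathcal N+\phi_1$. On $R/4\le|z|\le R$ we have $\varrho-\mathcal N=o(1)$ as $R\to0$, $|\nabla\varrho|\lesssim R^{-1}$ and $|\nabla^2\varrho|\lesssim R^{-2}$.

Let $r\ge R/4$ and $n_r=\nabla^\perp\mathcal N*(f1_{|z|>r})$. For $r+R/200\le|z|\le R$,
$$
\nabla^\perp\mathcal N*f-\nabla^\perp\mathcal N-n_r=O\big(JR^{-2}+m(r)R^{-1}\big)=O(R^{3/2}).
$$
Since $\nabla^\perp\varrho\cdot\nabla\varrho=0$, Step 1 shows that in this region the material derivative of $\varrho$ is
$$
D_t\varrho=n_r\cdot\nabla\varrho+O(R^{1/2}).\tag{3.2}
$$

Let $r_j=(20+j)R/80$. Choose a smooth function $F$ of $\varrho$, with values in $[0,1]$, equal to $0$ for $|z|\le r_j+R/200$ and to $1$ for $|z|\ge r_{j+1}$, with $|\nabla^2F|\lesssim R^{-2}$. By (3.2) and (2.3),
$$
\frac d{dt}\int Ff\lesssim R^{-2}m(r_j)^2+R^{1/2}m(r_j).
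$$
Hence $m(r_{j+1})\lesssim R^{1/2}m(r_j)$, and $m(r_{17})\lesssim R^{11}$.

It follows that $|n_{r_{17}}|\lesssim(\|f\|_\infty m(r_{17}))^{1/2}\lesssim R^{3/2}$, so $|D_t\varrho|\lesssim R^{1/2}$ on $r_{18}\le|z|\le R$. Going from $|z|=r_{18}$ to $|z|=R/2$ changes $\varrho$ by a fixed amount. No particle of the support can do so before time $1$. ∎

## 4. Dissipation at the wall, part 1: rows of vortices

### 4.1. The initial datum

Fix $T$ and a divergence-free field $\bar u\in C_c^\infty(\mathbb D)$, with vorticity $\bar\omega$. The velocity of any vorticity bounded by $\|\bar\omega\|_\infty$ is tangent and log-Lipschitz. Its radial component at distance $\rho$ from the circle is therefore at most $C_0\rho(1+|\log\rho|)$. Fix $\rho_0>0$ such that every curve starting in $\operatorname{supp}\bar\omega$ with $\dot\rho\ge-(C_0+1)\rho(1+|\log\rho|)$ keeps $\rho\ge2\rho_0$ on $[0,T]$.

Let $\lambda$ be a large integer. For $k\ge0$, set $h_k=\lambda^{-17k}$ and $V_k=\lambda^{8k}$. For $k\ge1$, set
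$$
N_k=\lambda^{17k-7},\qquad L_k=\frac{2\pi}{N_k}=2\pi\lambda^7h_k,\qquad\Gamma_k=4\pi V_kh_k,\qquad R_k=h_k^{2000},\qquad\sigma_k=R_k^4,
$$
$$
\mu_k=\frac{\Gamma_kh_k}{L_k}=2\lambda^{-7}V_kh_k,\qquad E_k=N_k\Gamma_k^2=16\pi^2\lambda^{-7-k},\qquad\gamma_k=\lambda^32^kV_k .
$$
Row $k$ will have height $h_k$, speed $V_k$, spacing $L_k$ and dipole density $\mu_k$. Note that $\mu_{k+1}=\lambda^{-9}\mu_k$ and $E_k=8\pi^2\mu_kV_k$. Implicit constants may depend on $\bar u$ and $T$, but never on $\lambda$, $k$, $e$ or the number of rows.

Row $k$ consists of the vortices $a=(k,n)$, $n\in\mathbb Z/N_k$, with initial vorticities
$$
\omega_a(z,0)=\Gamma_k\sigma_k^{-2}\,\eta\Big(\frac{z-e^{inL_k-h_k}}{\sigma_k}\Big).
$$
We write $a+1=(k,n+1)$ and $\omega_k=\sum_n\omega_{(k,n)}$. The *background* $\omega_0$ starts from $\bar\omega$ and is regarded as level $0$. Let $\psi_k=G\omega_k$ and $u_k=\nabla^\perp\psi_k$, and set
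$$
u^0=\sum_{k\ge0}u_k(0),\qquad c_0=\lambda^{-7}E_1 .
$$
The barycenter of $\omega_a$ is $z_a=e^{ix_a-y_a}$, with $x_a$ lifted continuously to $\mathbb R$. The *external stream function* of $a$ is $\Psi_a=\sum_k\psi_k-\mathcal N*\omega_a$.

### 4.2. The feedback

Fix $e$ as in Theorem 1.1. Fix also $\Xi\in C_c^\infty(-1,1)$ such that
$$
\int\Xi(s)\,\frac{d^2}{ds^2}\Big(\frac1{\pi(1+s^2)}\Big)ds=\frac14 .
$$
The quantities below are functions of the history of the vorticities. They are defined by induction on $k$, starting from $\xi_1=g_1=0$. Within row $k$ we drop the index from $h,V,L,\Gamma,\mu,\gamma$.

*Energy defect.* Let $\mathcal E_k=\frac12\|u_0+\dots+u_{k-1}\|_{L^2}^2$ and
$$
\beta_k(t)=\frac{4\pi}{E_k}\big(e(t)-e(0)-\mathcal E_k(t)+\mathcal E_k(0)\big),\qquad s_a(t)=nL+V\int_0^t(1-\beta_k).\tag{4.1}
$$

*Position errors.* The reference position of $a$ is $X_a+\xi_k(X_a,t)$, where $X_a=s_a+Z_a$. Here $Z_a(0)=0$ and
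$$
\dot Z_a=V\bar q_a-\gamma Z_a,\qquad q_a=\frac{x_a-X_a-\xi_k(X_a,t)}{\lambda^{13}h},\qquad\bar q_a=L\sum_{b\text{ in row }k}\kappa_{k+1}(s_a-s_b)\,q_b .\tag{4.2}
$$

*Commands.* Let $w_a=y_a/h-1$ and $D_a=\big(\xi_k(X_{a+1},t)-\xi_k(X_a,t)\big)/L$. The desired value of $w_a$, and the command for $a$, are
$$
w_a^*=\beta_k+\frac{g_k(s_a,t)}\mu-D_a+(q_a-\bar q_a)+\frac{\gamma Z_a}V,\qquad\theta_a=\lambda^{20}(w_a^*-w_a).\tag{4.3}
$$

*Instructions for the next row.* As $2\pi$-periodic functions, we set
$$
\xi_{k+1}(X,t)=\lambda^{-4}h\sum_a\theta_a(t)\,\Xi\Big(\frac{X-x_a(t)}h\Big),\tag{4.4}
$$
$$
g_{k+1}=\mu\beta_k+g_k-\Pi_k\nu_k,\qquad\text{where }\nu_k=\mu L\sum_a\Big(w_a-\frac{\gamma Z_a}V\Big)\delta_{x_a}.\tag{4.5}
$$
The function $g_k$ is a trigonometric polynomial of degree at most $2^k$. At $t=0$, all of $\beta_k,q_a,w_a,\theta_a,\xi_k,g_k$ vanish.

The displacement $\xi_{k+1}$ will push the vortex $a$ vertically at a speed proportional to $\theta_a$. The function $g_{k+1}$ cancels the fast part of the long waves of row $k$. Long-wave position errors are not corrected at once, but are stored in $Z_a$ and released slowly.

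### 4.3. Reduction to finitely many rows

Keep only the levels $0,\dots,K$, and transport them by (2.4) with the following drift. Let $t_\ell=\ell h_K/(\lambda V_K)$. On $[t_\ell,t_{\ell+1})$, the drift $W$ is a fixed smooth divergence-free field of size $O(\lambda^{-20}V_K)$, such that:

- it is supported in the discs $B(z_a(t_\ell),h_K/4)$, with $a$ in row $K$;
- it equals the constant $-\lambda^{-20}V_K\theta_a(t_\ell)z_a(t_\ell)$ on $B(z_a(t_\ell),h_K/8)$.

The solution is obtained one time step after the other.

**Theorem 4.1.** *If $\lambda$ is large enough, depending only on $\bar u$ and $T$, this solution exists on $[0,T]$ for every $K$ and $e$. For $1\le k\le K$ and $a$ in row $k$, it satisfies*
$$
\operatorname{supp}\omega_0\subset\{|z|\le1-\rho_0\},\qquad\operatorname{supp}\omega_a\subset\overline B(z_a,R_k),\tag{4.6}
$$
$$
|\theta_a|\le1,\qquad|q_a|\le\lambda^{-7},\qquad|\beta_k|\le\lambda^{-6},\qquad|g_k|\le\lambda^{-8}\mu_k .\tag{4.7}
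$$
*Moreover $|\beta_{K+1}|\le1$, $|w_a|\lesssim\lambda^{-4}$, and*
$$
|\dot z_a|+\sup_{B(z_a,R_k)}|\nabla\Psi_a|+\gamma_k|Z_a|+\lambda^8|\dot Z_a|\lesssim V_k,\qquad\|u_k\|_{L^2}^2\lesssim E_k\log\frac1{\sigma_k}.\tag{4.8}
$$

*Proof of Theorem 1.1.* By (4.8), $\sum_{k\ge1}\|u_k(0)\|_{L^2}\lesssim\lambda^{-3}$. As $\bar u$ and $\lambda$ vary, the data $u^0$ therefore form a dense set. They do not depend on $e$.

*Step 1: the limit $K\to\infty$.* Each $\omega_k$ is supported in a compact set independent of $K$. Near this set the other levels have harmonic stream functions, bounded uniformly in $K$, because $\int(1-|z|)\omega_j\lesssim\mu_j$. For $K>k$, the drift $W$ vanishes there. So $\omega_k$ solves (2.4) with a drift whose spatial derivatives are bounded uniformly in $K$.

Along a subsequence, every $\omega_k$ converges in $C([0,T];C^m)$ for all $m$. The series $\sum u_k$ converges, uniformly in $K$, in $C([0,T];L^2)$ by (4.8). It also converges in $C([0,T];C^\infty(\mathbb D))$, since $\psi_j=O(\mu_j)$ is harmonic on any given compact set for large $j$.

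The limit $u=\sum u_k$ has initial value $u^0$ and transports each $\omega_k$. In particular $\omega_k$ is $C^1$ in time, and the vorticity equation holds classically in $\mathbb D$. Since $|\beta_{K+1}|\le1$ and $E_{K+1}\to0$, formula (4.1) gives $\frac12\|u(t)\|_{L^2}^2=e(t)$.

*Step 2: differentiability in time.* The quantities of Section 4.2 converge to those associated with the limit. These are $C^1$ in time by induction on $k$, and they obey (4.6)–(4.8).

Fix $r<1$ and $k_0$ such that $h_{k_0}\ll1-r$. In this step constants may depend on $r$. For $|z|\le r$, let $\phi_z(x')=P(x-x',y)-\frac1{2\pi}$. This function has mean zero, and its Fourier coefficients are $O(r^{|n|})$. By (4.5), for $k\ge k_0$,
$$
\psi_k(z)=\frac\Gamma{2\pi}\sum_ay_a+\langle g_k-g_{k+1},\phi_z\rangle+\mathcal R_k(z,t),
$$
where $\mathcal R_k$ is harmonic in $z$ and equals
$$
\Big[\psi_k(z)-\Gamma\sum_ay_aP(x-x_a,y)\Big]+\mu L\sum_a\Big(1+\frac{\gamma Z_a}V\Big)\phi_z(x_a)+\langle\nu_k,(1-\Pi_k)\phi_z\rangle .
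$$
We bound the time derivatives of these three terms. By (2.3) and (4.8),
$$
\frac d{dt}\int G(z,z')\,\omega_a(z')\,dz'=\Gamma\frac d{dt}G(z,z_a)+O(\Gamma^2+\Gamma VR_k).
$$
Also, $G(z,z_a)-y_aP(x-x_a,y)$ is $y_a^2$ times a smooth function. So the first term has derivative $O(E_k)$. The second has derivative $O(\mu V+\lambda^{-8}\mu\gamma)=O(2^kE_k)$. The third has derivative $O(2^kV_kh_k^{-1}r^{2^k})$. All three bounds are summable in $k$.

Since $g_k\to0$, the sum $\sum_{k\ge k_0}\psi_k$ differs from $\langle g_{k_0},\phi_z\rangle+\sum_{k\ge k_0}\mathcal R_k$ by a function of time alone. The latter expression is harmonic in $z$ and $C^1$ in $t$. Hence $u\in C^1([0,T];C^\infty(\mathbb D))$. Finally, $\partial_tu+u\cdot\nabla u$ is curl-free in $\mathbb D$, which defines $p$. ∎

## 5. Dissipation at the wall, part 2: the uniform estimates

We now prove Theorem 4.1. The conditions (4.6) and (4.7) hold strictly at $t=0$. We work on the maximal interval on which they hold, and we show that they improve if $\lambda$ is large. We write $\xi'=\partial_X\xi$.

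### 5.1. Geometry of the rows

Let $Q$ be the supremum of $|q_b|$ over row $k$ and over our time interval. By (2.5) and (4.2),
$$
V|\bar q_a|+\gamma|Z_a|+|\dot Z_a|\lesssim QV,\qquad\gamma|Z_{a+1}-Z_a|+|\dot Z_{a+1}-\dot Z_a|\lesssim2^kLQV.\tag{5.1}
$$
In particular, $X_{a+1}-X_a=L(1+O(\lambda^{-10}))$.

Suppose that the gaps in row $k-1$ exceed $L_{k-1}/2$. Then the bumps of $\xi_k$ are disjoint, so $|\partial_X^m\xi_k|\lesssim\lambda^{-4}h_{k-1}^{1-m}$. It follows that $D_a=\xi_k'(X_a)+O(\lambda^{-14})$ and
$$
x_a=X_a+\xi_k(X_a)+O(\lambda^6h),\qquad w_a=-\xi_k'(X_a)+O(\lambda^{-6}).\tag{5.2}
$$
Thus $x_{a+1}-x_a=L(1+O(\lambda^{-1}))$ and $|w_a|\lesssim\lambda^{-4}$. By induction on $k$, all of this holds for every row.

### 5.2. Velocities of the vortices

Let $a$ be in row $k$. Write $\Psi_a$ as the sum of the image term $\frac1{2\pi}\int\log|1-z\bar z'|\,\omega_a(z')\,dz'$ and of the stream functions $\Psi_{a,j}$ of the levels $j$, with $a$ itself omitted. These functions are harmonic in $B(z_a,h_k/4)$. Summing (2.1) over the rows, we find in this disc
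$$
|\Psi_{a,j}|\lesssim\begin{cases}V_jh_k&j<k,\\ \lambda^{-14}V_kh_k&j=k,\\ \mu_j&j>k,\end{cases}\qquad\qquad|\partial_x\Psi_{a,j}|\lesssim\begin{cases}V_jh_k/h_j&j<k,\\ \lambda^{-21}V_k&j=k.\end{cases}\tag{5.3}
$$
For $j=0$ we used that $\psi_0$ is bounded, harmonic near the circle, and zero on it.

Interior estimates for harmonic functions give $|\nabla\Psi_a|+h_k|\nabla^2\Psi_a|\lesssim V_k$ on $B(z_a,h_k/8)$. By (2.3), $\dot z_a$ is the average of $\nabla^\perp\Psi_a+W$ with respect to $\omega_a$, so $|\dot z_a|\lesssim V_k$. During one time step the vortices of row $K$ thus move by $O(h_K/\lambda)$. Consequently $W$ is constant on each of them, and it vanishes on the other levels.

Set $\tilde\theta_a=\theta_a(t)$ if $k<K$, and $\tilde\theta_a=\theta_a(t_\ell)$ for $t\in[t_\ell,t_{\ell+1})$ if $k=K$.

**Lemma 5.1.** *For $a$ in row $k$,*
$$
\dot x_a=V_k\big(1-w_a+O(\lambda^{-8})\big),\qquad\dot y_a=\lambda^{-20}V_k\big(\tilde\theta_a+O(\lambda^{-1})\big).
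$$

*Proof.* Up to an error $O(V_kR_k/h_k)$, we may evaluate $\nabla^\perp\Psi_a$ at $z_a$, and replace $\omega_a$ by a point mass in the image term. That term then contributes nothing to $\dot y_a$, and contributes
$$
\frac{\Gamma_k}{2\pi(1-e^{-2y_a})}=V_k\big(1-w_a+O(\lambda^{-8})\big)
$$
to $\dot x_a$. By (5.3), all the $\Psi_{a,j}$ together contribute $O(\lambda^{-8}V_k)$ to $\dot x_a$. Those with $j\ne k+1$ contribute $O(\lambda^{-21}V_k)$ to $\dot y_a$, since $\mu_{k+2}/h_k=2\lambda^{-25}V_k$. For $k=K$, the claim now follows from the definition of $W$.

For $k<K$ it remains to compute $\partial_x\Psi_{a,k+1}(z_a)$. Write $\xi=\xi_{k+1}$, and let $P'$ and $P''$ denote $\partial_xP$ and $\partial_x^2P$ evaluated at $(x_a-X,y_a)$. By (5.2), on a vortex $b$ of row $k+1$ we have
$$
x'=X_b+\xi(X_b)+O(\lambda^{-11}h_k),\qquad y'=h_{k+1}\big(1-\xi'(X_b)+O(\lambda^{-6})\big).
$$
Formula (2.2), Taylor's formula and (2.1) give
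$$
\partial_x\Psi_{a,k+1}(z_a)=\mu_{k+1}L_{k+1}\sum_b\big[P'-\xi'P'-\xi P''\big]_{X=X_b}+O\big(\lambda^{-6}\mu_{k+1}/h_k\big).
$$
The gaps of the $X_b$ are $L_{k+1}(1+O(\lambda^{-10}))$, and $L_{k+1}\lesssim\lambda^{-10}h_k$. So the Riemann sum may be replaced by the integral within the same error. Since $\int P'=0$ and $\int\xi'P'=\int\xi P''$, this integral equals $-2\int\xi P''$.

By the normalization of $\Xi$, the bump of $\xi$ centered at $x_a$ contributes $\lambda^{-4}h_k^{-1}(\theta_a/4+O(\lambda^{-4}))$ to $\int\xi P''$. By (2.1), the other bumps contribute $O(\lambda^{-32}h_k^{-1})$. As $\mu_{k+1}/h_k=2\lambda^{-16}V_k$, we obtain
$$
-\partial_x\Psi_{a,k+1}(z_a)=\lambda^{-20}V_k\big(\theta_a+O(\lambda^{-2})\big).\qquad∎
$$

### 5.3. Tracking

Let $\Upsilon_k=V_k/h_{k-1}=\lambda^{-17}V_k/h_k$, and note that $2^kV_k\le2\Upsilon_k$.

We first estimate $\dot\beta_k$. For $k\le K$,
$$
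\dot{\mathcal E}_k=\sum_{j<k}\int\omega_j\Big(\sum_{i\ge k}u_i\Big)\cdot\nabla\sum_{i<k}\psi_i .
$$
On a vortex $a$ of row $j$, the first bracket is $O(\mu_k/h_j)$, with gradient $O(\mu_k/h_j^2)$. The last factor is $\nabla\mathcal N*\omega_a+O(V_j)$. By (2.3), row $j$ contributes $O(E_j\mu_k/h_j^2)$, while the background contributes $O(\mu_k)$. Hence $|\dot{\mathcal E}_k|\lesssim\mu_kV_{k-1}^2/h_{k-1}$. Together with $|e'|\le\lambda^{-7}E_1$, this yields
$$
|\dot\beta_k|\lesssim\lambda^{-15}\Upsilon_k,\qquad|\beta_1|\lesssim\lambda^{-7}.\tag{5.4}
$$

**Lemma 5.2.** *For $a$ in row $k$, we have $|q_a|\lesssim\lambda^{-8}$ and $|\theta_a|\lesssim\lambda^{-1}$. Moreover,*
$$
|\dot\theta_a|\le V_k/h_k,\qquad|\partial_tg_{k+1}|\le\lambda^{-5}\mu_{k+1}\Upsilon_{k+1}.\tag{5.5}
$$

*Proof.* We argue by induction on $k$. From (5.5) for row $k-1$, or trivially if $k=1$,
$$
|\partial_t\xi_k|+h_{k-1}|\partial_t\xi_k'|\lesssim\lambda^{-12}V_k,\qquad|\partial_tg_k|\le\lambda^{-5}\mu_k\Upsilon_k .
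$$
By Lemma 5.1, (4.3) and (4.7),
$$
\dot x_a=V\big(1-\beta_k+\xi_k'(X_a)-q_a+\bar q_a\big)-\gamma Z_a+O(\lambda^{-8}V).
$$
By (4.1) and (4.2),
$$
\frac d{dt}\big(X_a+\xi_k(X_a,t)\big)=V\big(1-\beta_k+\xi_k'(X_a)+\bar q_a\big)-\gamma Z_a+O(\lambda^{-10}V).
$$
Subtracting, we get
$$
\lambda^{13}\frac hV\,\dot q_a=-q_a+O(\lambda^{-8}).
$$
Since $q_a(0)=0$, it follows that $|q_a|\lesssim\lambda^{-8}$ and $|\dot q_a|\lesssim\lambda^{-4}\Upsilon_k$. From now on (5.1) holds with $Q\lesssim\lambda^{-8}$.

We claim that $|\dot w_a^*|\lesssim\lambda^{-4}\Upsilon_k$, and we check each term of (4.3).

- For $\beta_k$ this is (5.4).
- For $g_k(s_a,t)/\mu$ it follows from the bound on $\partial_tg_k$ and from $|\partial_xg_k|\lesssim2^k\lambda^{-8}\mu$.
- For $D_a$ it follows from the bounds on $\xi_k'$, $\xi_k''$ and $\partial_t\xi_k'$, together with (5.1).
- For $q_a-\bar q_a$ it follows from the bound on $\dot q_a$ and (2.5).
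- Finally, $\gamma|\dot Z_a|/V\lesssim\lambda^{-5}2^kV$.

Lemma 5.1 now gives
$$
\frac hV\,\dot\theta_a=-\tilde\theta_a+O(\lambda^{-1}).
$$
In particular $|\dot\theta_a|\lesssim V/h$, so $\tilde\theta_a=\theta_a+O(\lambda^{-1})$ also when $k=K$. Therefore $|\theta_a|\lesssim\lambda^{-1}$ and $|\dot\theta_a|\lesssim\lambda^{-1}V/h$.

Lastly, we differentiate (4.5) and use (2.5) and $|\dot w_a|\lesssim\Upsilon_k$. This gives
$$
|\partial_tg_{k+1}|\lesssim\mu_k\Upsilon_k=\lambda^{-16}\mu_{k+1}\Upsilon_{k+1}.
$$
For large $\lambda$ we obtain (5.5). ∎

### 5.4. The supports

On the support of the background, the rows induce a velocity $O(\mu_1)$, which is less than $\rho_0$ for large $\lambda$. By the choice of $\rho_0$, this support stays in $\{|z|\le1-2\rho_0\}$.

Let $a$ be in row $k$ and $|z|\le h_k/8$. For a vortex $b\neq a$ of row $j$, (2.3) bounds the time derivative of $G\omega_b$ near $z_a$ by $O(\Gamma_j^2h_k^{-2}+\Gamma_jV_jh_k^{-1})$. Since $N_j\Gamma_j\lesssim V_j$, we get
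$$
\Big|\frac d{dt}\Psi_{a,j}(z_a(t)+z,t)\Big|\lesssim h_k^{-2}\max(V_j,V_k)^2 .
$$
The background and the image term obey the same bound, with $j=0$ and $j=k$ respectively. For $j>k$ we also have $|\Psi_{a,j}|\lesssim\mu_j\lesssim V_j^{-9/8}$. Since
$$
\sum_j\min\big(V_j^{-9/8},V_j^2\tau\big)\lesssim\tau^{9/25},
$$
the harmonic function $\Psi_a(z_a(t)+\cdot,t)$ is $\vartheta$-Hölder in time, with constant $O(h_k^{-3})$.

Now use the time variable $\Gamma_kt\le1$, and set
$$
f=\Gamma_k^{-1}\omega_a(z_a+\cdot),\qquad\phi(z)=\Gamma_k^{-1}\big(\Psi_a(z_a+z)-\Psi_a(z_a)-\nabla\Psi_a(z_a)\cdot z\big).
$$
The drift is constant on the vortex, so it disappears in this frame. Since $\Gamma_k\ge h_k$, the bounds on $\phi$ required in Proposition 3.1 hold with constant $O(h_k^{-7})$. This is less than $h_k^{-10}=R_k^{-1/200}$. Therefore
$$
\operatorname{supp}\omega_a\subset B(z_a,R_k/2),\qquad|H(f(t))-H(f(0))|\le R_k^2,\tag{5.6}
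$$
and (4.6) is improved.

### 5.5. The energy and the long waves

We have
$$
\mathcal E_{k+1}-\mathcal E_k=\frac12\int\omega_k\psi_k+\sum_{j<k}\int\omega_k\psi_j .
$$
By (5.3), the interactions between distinct vortices, and with the background, add up to $O(\lambda^{-8}E_k)$. The self-interaction of the vortex $a$ is
$$
\Gamma_k^2\Big(H(f)+\frac1{4\pi}\log(2y_a)+O(h_k)\Big).
$$
Since $H(f)\lesssim\log(1/\sigma_k)$, the same computation gives the $L^2$ bound in (4.8).

As $\sum_aD_a=0$ and $|w_a|\lesssim\lambda^{-4}$, formula (4.3) shows that the mean of $\log(1+w_a)$ over the row is $\beta_k+O(\lambda^{-8})$. Using (5.6), we obtain
$$
(\mathcal E_{k+1}-\mathcal E_k)(t)-(\mathcal E_{k+1}-\mathcal E_k)(0)=\frac{E_k}{4\pi}\big(\beta_k+O(\lambda^{-8})\big).
$$
By (4.1), this says that $E_{k+1}\beta_{k+1}=O(\lambda^{-8}E_k)$. Together with (5.4), it gives
$$
|\beta_k|\lesssim\lambda^{-7}\qquad\text{for }1\le k\le K+1 .
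$$

It remains to estimate $g_{k+1}$. Let $m_a=\beta_k+g_k(s_a)/\mu+q_a-\bar q_a$, which is $O(\lambda^{-7})$. By (4.3),
$$
\mu^{-1}\Pi_k\nu_k(x)=L\sum_a\big(m_a-D_a-\lambda^{-20}\theta_a\big)\kappa_k(x-x_a).
$$
The term with $\theta_a$ is $O(\lambda^{-20})$. The term with $D_a$ vanishes if $k=1$. For $k\ge2$, summation by parts bounds it by $O(2^k\|\xi_k\|_\infty)=O(\lambda^{-21})$.

By (5.1) and (4.2), we have $2^k|x_a-s_a|\lesssim\lambda^{-11}$. So in the term with $m_a$ we may replace $x_a$ by $s_a$, at the cost of $O(\lambda^{-18})$. The points $s_a$ are equally spaced, hence Riemann sums over them are exact for trigonometric polynomials of degree less than $N_k$. Since $\Pi_kg_k=g_k$ and $\Pi_k(1-\Pi_{k+1})=0$, it follows that
$$
L\sum_am_a\,\kappa_k(x-s_a)=\beta_k+\frac{g_k(x)}\mu .
$$
By (4.5), $|g_{k+1}|\lesssim\lambda^{-18}\mu_k=\lambda^{-9}\mu_{k+1}$.

For large $\lambda$, all the conditions in (4.6) and (4.7) are now improved, so they hold up to time $T$. The remaining bounds of Theorem 4.1 were obtained along the way. ∎

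## 6. Energy conservation on Lipschitz domains

We prove Theorem 1.2. We mollify after pushing the domain into itself, as in [EG]. We then project, so that the pressure never appears, in the spirit of [W]. We use that the Leray projector $\mathbb P$ of a bounded Lipschitz domain is bounded on $L^3$. This is [FMM] for $d\ge3$ and [Mi] for $d=2$. All norms $\|\cdot\|_r$ below are taken in space-time, and constants may depend on $u$ and $\Omega$.

*Step 1: dyadic quantities.* Extend $u$ to an element of $L^3(0,T;W^{1/3,3}(\mathbb R^d))$, and set
$$
a_j=2^{j/3}\sup_{|h|\le2^{-j}}\|u(\cdot+h)-u\|_3+2^{-2j/3}\|u\|_3,\qquad U_j=a_0+\dots+a_j .
$$
Then $(a_j)\in\ell^3$, and $2^{-j/3}a_j$ is non-increasing. Denote by a subscript $j$ the mollification at scale $2^{-j}$, so that
$$
\|u-u_j\|_3\lesssim2^{-j/3}a_j,\qquad\|\nabla u_j\|_3\lesssim2^{2j/3}a_j .
$$
Let $\Sigma_j$ be the set of points of $\Omega$ within distance $2^{2-j}$ of the boundary, with $\Sigma_0=\Omega$. For $i\le j$ we have the trace inequality
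$$
\|g\|_{L^3(\Sigma_j)}\lesssim2^{-j/3}\big(2^{i/3}\|g\|_3+2^{-2i/3}\|\nabla g\|_3\big).
$$
Applying it to $u_0$ and to the differences $u_i-u_{i-1}$, we get $\|u_j\|_{L^3(\Sigma_j)}\lesssim2^{-j/3}U_j$.

*Step 2: the regularized energy.* Let $\varepsilon=2^{-k}$ with $k$ large. By the cone property, there is a fixed smooth field $Y$ such that $\Phi=\mathrm{id}+\varepsilon Y$ maps $\Omega$ into itself, at distance at least $2\varepsilon$ from the boundary. Put
$$
\hat u=u_k\circ\Phi,\qquad\hat R=\big((u\otimes u)_k-u_k\otimes u_k\big)\circ\Phi,\qquad\nabla\pi=(1-\mathbb P)\hat u .
$$
For $j\le k$,
$$
\|\hat u-u_j\|_3\lesssim2^{-j/3}a_j,\qquad\|\hat u\|_{L^3(\Sigma_j)}\lesssim2^{-j/3}U_j .
$$
Since $(1-\mathbb P)u=0$ and $\Delta\pi=\operatorname{div}\hat u=O(\varepsilon|\nabla u_k|\circ\Phi)$, we have
$$
\|\nabla\pi\|_3+\|\Delta\pi\|_3\lesssim\varepsilon^{1/3}a_k .
$$
The commutator estimate of [CET] gives
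$$
\|\hat R\|_{3/2}+\varepsilon\|\nabla\hat R\|_{3/2}\lesssim\varepsilon^{2/3}a_k^2 .
$$

If $\varphi\in C_c^\infty(\Omega)$ is divergence-free, then so is its Piola transform under $\Phi$. The mollification of this transform is an admissible test field. Hence $v=\mathbb P(D\Phi^T\hat u)$ solves
$$
\partial_tv=-\mathbb P\big(D\Phi^T[\operatorname{div}(u\otimes u)_k]\circ\Phi\big).
$$
The field in parentheses is $O(\varepsilon^{-2/3})$ in $L^{3/2}$, and it differs from $\hat u\cdot\nabla\hat u+\operatorname{div}\hat R$ by $O(\varepsilon^{1/3})$ in that norm. Also, $v=\hat u-\nabla\pi+O(\varepsilon)$ in $L^3$.

Let $M(u)=u\otimes u-\frac12|u|^2I$. Since $\hat u-\nabla\pi$ is orthogonal to $\nabla|\hat u|^2$, we obtain, up to an error $o(1)$ in $L^1(0,T)$,
$$
\frac d{dt}\frac12\int_\Omega|v|^2=\int_\Omega\nabla\pi\cdot\operatorname{div}M(\hat u)-\int_\Omega(\hat u-\nabla\pi)\cdot\operatorname{div}\hat R .\tag{6.1}
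$$

*Step 3: the flux.* Take a partition of unity $\chi_0,\dots,\chi_k$ of $\Omega$, with $\operatorname{supp}\chi_j\subset\Sigma_j$ and $|\nabla\chi_j|\lesssim2^j$. For $j<k$, we require $\chi_j$ to be supported at distance $\gtrsim2^{-j}$ from the boundary.

In the last integral of (6.1), we integrate by parts only the piece containing $(1-\chi_k)\hat u$. By Hölder's inequality, the whole integral is $O(a_k^2U_k)$ in $L^1(0,T)$. The same bound holds directly for the piece of the first integral carrying $\chi_k$.

For $j<k$, write $M(\hat u)=M(u_j)+(M(\hat u)-M(u_j))$. On $\Sigma_j$,
$$
\|\nabla M(u_j)\|_{3/2}+2^j\|M(\hat u)-M(u_j)\|_{3/2}\lesssim2^{j/3}U_ja_j .
$$
The interior Calderón–Zygmund estimate gives $\|\nabla(\chi_j\nabla\pi)\|_3\lesssim2^j\varepsilon^{1/3}a_k$. Integrating the second summand by parts, we see that the piece carrying $\chi_j$ is $O(2^{(j-k)/3}a_kU_ja_j)$. Altogether,
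$$
\int_0^T\Big|\frac d{dt}\int_\Omega|v|^2\Big|\,dt\lesssim U_ka_kb_k+o(1),\qquad b_k=\sum_{j\le k}2^{(j-k)/3}a_j .
$$

Now $U_k\lesssim k^{2/3}$ by Hölder's inequality, and $(b_k)\in\ell^3$. Since $\sum(a_kb_k)^{3/2}<\infty$, we have $\liminf k^{2/3}a_kb_k=0$. Along a subsequence, the total variation of $\|v(t)\|_{L^2}^2$ therefore tends to zero. As $v\to u$ in $L^3$, the theorem follows. ∎

## 7. Final comments and extensions

### 7.1. The gap between the two theorems

The vortex cores in Theorem 1.1 are so small that $u\notin L^3(\mathbb D)$. We therefore do not show that the exponent $1/3$ in Theorem 1.2 is sharp among solutions that are classical in the interior. We also do not know whether a bounded example exists. Larger cores would require confinement for much longer times than Proposition 3.1 provides.

### 7.2. Wall friction and the inviscid limit

Our solutions satisfy the usual weak formulation with interior test fields, with a continuous pressure. We claim nothing about test fields that are merely tangent to the boundary: the mechanism passes a tangential force from row to row down to the wall. Whether such solutions can be inviscid limits of no-slip Navier–Stokes flows remains open.
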